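\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\OO{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\KK{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\fa{{\mathfrak a}}
\def\Ch{{\sf Ch}}
\def\Pres{{\sf Pres}}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}

\title{Colimits, depth and associated primes in group cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

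\begin{abstract}
Colimits over a category of relative presentations are used to bound the depth of the mod $p$ cohomology of a finite $p$-group. It is shown that Carlson's depth conjecture fails for every prime $p$, and that the smallest dimension of an associated prime is not bounded by any function of the depth. For every $p$ and $e$, a finite $p$-group is constructed whose cohomology has depth $3$, while all its associated primes have dimension at least $e$. For $p=2$ such groups are constructed with depth $2$, which is the least possible value.
\end{abstract}

\maketitle

\section{\bf Introduction}

For a finite $p$-group $\Gamma$, write $H^*(\Gamma)$ for its cohomology with coefficients in $k=\mathbb F_p$. Let $\depth(\Gamma)$ be the depth of this ring, $\omega(\Gamma)$ the minimum of $\dim H^*(\Gamma)/\mathfrak p$ over its associated primes $\mathfrak p$, and $z(\Gamma)$ the rank of the centre of $\Gamma$. Then
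$$z(\Gamma)\leq \depth(\Gamma)\leq \omega(\Gamma).$$
The first inequality is a theorem of Duflot \cite{Duflot}, and the second is general commutative algebra. In \cite[Question 3.1]{Carlson}, Carlson asked whether the second one is always an equality. The positive answer became known as \emph{Carlson's depth conjecture}. Green \cite{Green} proved it when $\depth(\Gamma)=z(\Gamma)$ (see also \cite{Kuhn}). In particular, depth $1$ forces $\omega=1$.

In 2026 a computer-assisted counterexample for $p=2$ was announced: the group number $859$ of order $128$ has depth $2$ and no associated prime of dimension $2$. (We quote this announcement from memory, and nothing below depends on it.) Direct products of copies of finitely many groups have bounded ratio $\omega/\depth$. So such an example leaves open whether $\omega$ is bounded in terms of the depth, even linearly, and it says nothing about odd primes.

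This paper settles both questions. Our upper bound for the depth is phrased in terms resembling the work of Ivanov, Mikhailov and Sosnilo \cite{IMS}. They describe homology as a colimit of a simple functor on a category of presentations. Since that category is strongly connected, the colimit is the \emph{largest constant quotient} of the functor. The same description of the colimit applies to presentations $k[Y]\twoheadrightarrow k$ of the trivial module by permutation modules, and to the functor $Y\mapsto H_n(\Gamma,k[Y])$. It comes with a map
\begin{equation}\label{eq_comparison}
\colim\, H_n(\Gamma,k[Y])\longrightarrow H_n(\Gamma).
\end{equation}
Suppose that the stabilizers of the points of $Y$ have large centres. For $\omega(\Gamma)$ to be large, it is enough that \eqref{eq_comparison} be onto for all $n$, that is, that $H_n(\Gamma)$ be \emph{some} constant quotient. For the depth to be large, in the situation that we study, $H_n(\Gamma)$ has to be the \emph{largest} one. This can fail already for $n=1$. The reason is visible in $Q=(\ZZ/p)^2$: its $p+1$ subgroups of order $p$ give $p+1$ independent classes in the colimit, whereas $H_1(Q)$ has dimension $2$.

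We prove the following statements.
\begin{enumerate}
\item Let $\Gamma\twoheadrightarrow Q$ be an epimorphism, and let $s$ be the maximal rank of an elementary abelian subgroup whose centralizer maps onto $Q$. If the preimages of all subgroups of order $p$ have centres of rank greater than $s$, then $\depth(\Gamma)\leq s+1$ (Theorem \ref{th_criterion}).

\item For every prime $p$ and every $e$ there is a finite $p$-group $\Gamma$ with
$$\omega(\Gamma)\geq e,\qquad \depth(\Gamma)=z(\Gamma)+1=\begin{cases}2,& p=2,\\ 3,& p \text{ odd}\end{cases}$$
(Theorem \ref{th_main}). Thus no version of Green's theorem bounds $\omega$ when the depth exceeds Duflot's bound by one.

\item For every $p$ and every $d\geq 3$, the invariant $\omega$ is unbounded on the $p$-groups of depth $d$. On the $2$-groups of depth $d\geq 1$ it is bounded if and only if $d=1$ (Corollary \ref{cor_all}).

\item For odd $p$ there is a counterexample of order $p^{p^2+p+1}$, with depth $3$ and $\omega\geq p+1$ (Proposition \ref{prop_small}).
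\end{enumerate}
The one case that we do not decide is depth $2$ for odd $p$. No machine computation is used.

Several ingredients have predecessors. The relation between depth and limits over centralizers was studied by Henn \cite{Henn} and Notbohm \cite{Notbohm}. Our groups are finite quotients of crystallographic groups, and the independence of their cohomology from the chosen deep sublattice is in the spirit of \cite{CarlsonCoclass} and \cite{DGG}. Lemma \ref{lemma_monomial} is Nakaoka's argument for wreath products \cite{Nakaoka}. Lemma \ref{lemma_formal} and Proposition \ref{prop_cyclotomic} are mod $p$ forms of degeneration results from \cite{AGPP} and \cite{LL}.

Section 2 lists the known theorems on depth that we need. Section 3 introduces relative presentations and derives the upper bound for the depth from the colimit. Section 4 describes the chain complexes of extensions by lattices and of their finite quotients. In Section 5 we construct the groups and prove the main theorem. Section 6 contains the smaller examples.

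\section{\bf Depth, detection and transfer}

Throughout, $p$ is a prime, $k=\mathbb F_p$, and omitted coefficients are $k$. In this section $\Gamma$ is a finite $p$-group. Let $R$ be $H^*(\Gamma)$ if $p=2$, and its even part if $p$ is odd. This is a finitely generated commutative graded algebra. We compute $\depth(\Gamma)$ and $\omega(\Gamma)$ by viewing $H^*(\Gamma)$ as an $R$-module, which gives the usual invariants. For a subgroup $\Delta$, the $R$-module $H^*(\Delta)$ is finitely generated by the Evens--Venkov theorem, so its depth over $R$ equals $\depth(\Delta)$.

We use four published results.

\begin{Theorem}[Duflot \cite{Duflot}]\label{th_duflot}
$\depth(\Gamma)\geq z(\Gamma)$.
\end{Theorem}

\begin{Theorem}[Green \cite{Green}]\label{th_green}
If $\depth(\Gamma)=z(\Gamma)$, then $\omega(\Gamma)=z(\Gamma)$.
\end{Theorem}

\begin{Theorem}[Benson \cite{Benson}]\label{th_benson}
Let $\mathcal X$ be a set of subgroups of $\Gamma$, and let $J\subseteq H^*(\Gamma)$ be the sum of the images of the corestrictions from the members of $\mathcal X$. Let $J'$ be the intersection of the kernels of the restrictions to those elementary abelian subgroups $A$ for which $C_\Gamma(A)$ is not conjugate into a member of $\mathcal X$. Then $\sqrt J=\sqrt{J'}$. In particular, $\dim H^*(\Gamma)/J$ is the maximal rank of such an $A$.
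\end{Theorem}

\begin{Theorem}[Ischebeck, see {\cite[Theorem 17.1]{Matsumura}}]\label{th_ischebeck}
For nonzero finitely generated graded $R$-modules $M$ and $N$ one has $\Ext^i_R(N,M)=0$ for $i<\depth M-\dim N$.
\end{Theorem}

The last theorem is stated in \cite{Matsumura} for local rings. The graded version follows by localizing at the ideal $R^{>0}$.

A set of subgroups \emph{detects} a cohomology group if the restriction maps to these subgroups are jointly injective.

\begin{Lemma}[cf. \cite{Carlson}]\label{lemma_detection}
If $H^*(\Gamma)$ is detected by subgroups $\Delta$ with $z(\Delta)\geq e$, then $\omega(\Gamma)\geq e$.
\end{Lemma}
\begin{proof}
Let $\mathfrak p\subset R$ be an associated prime of $H^*(\Gamma)$. Then $\Hom_R(R/\mathfrak p,H^*(\Delta))\neq 0$ for one of the subgroups $\Delta$. Theorems \ref{th_ischebeck} and \ref{th_duflot} give $\dim R/\mathfrak p\geq\depth(\Delta)\geq e$.
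\end{proof}

\section{\bf Colimits over the category of relative presentations}

In this section we fix a finite $p$-group $\Gamma$ and an epimorphism
$$\varphi:\Gamma\twoheadrightarrow Q=(\ZZ/p)^2.$$
Let $Q_0,\dots,Q_p$ be the subgroups of order $p$ in $Q$, and put $\Gamma_i=\varphi^{-1}(Q_i)$. A subgroup of $\Gamma$ maps onto $Q$ if and only if it lies in no $\Gamma_i$. Denote by $s(\varphi)$ the maximal rank of an elementary abelian subgroup $A\leq\Gamma$ such that $\varphi(C_\Gamma(A))=Q$. Clearly $z(\Gamma)\leq s(\varphi)$.

\begin{Definition}
A \emph{relative presentation} is a finite $Q$-set $Y$ such that $Y^Q=\emptyset$ and $Y^{Q_i}\neq\emptyset$ for all $i$. We denote by $\Pres$ (a skeleton of) the category of such sets and equivariant maps.
\end{Definition}

The conditions say that $k[Y]$ is a sum of modules induced from proper subgroups, and that $k[Y]\twoheadrightarrow k$ splits over every proper subgroup. Consider the functors
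$$\HH_n:\Pres\longrightarrow {\sf Vect},\qquad \HH_n(Y)=H_n(\Gamma,k[Y]).$$
The augmentations induce maps $\colim\HH_n\to H_n(\Gamma)$.

\begin{Lemma}\label{lemma_coequalizer}
For every $Y\in\Pres$, the space $\colim\HH_n$ is the coequalizer of the two maps $\HH_n(Y\times Y)\rightrightarrows\HH_n(Y)$ induced by the projections.
\end{Lemma}
\begin{proof}
Every stabilizer in one object of $\Pres$ fixes a point in any other object. Hence there is a morphism between any two objects, that is, $\Pres$ is strongly connected. By \cite[Proposition 2.12]{IMS}, the colimit over such a category is the largest constant quotient: it is the quotient of $\HH_n(Y)$ by the images of $\HH_n(\alpha)-\HH_n(\beta)$ for all pairs $\alpha,\beta:Y'\to Y$. The set $Y\times Y$ belongs to $\Pres$, and every such pair factors through the two projections.
\end{proof}

From now on $Y=\bigsqcup_{i=0}^pQ/Q_i$, and $k^Y$ is the module of functions on $Y$. By the lemma, the graded dual of $\colim \HH_*$ is the equalizer
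$$\LL={\rm eq}\big(H^*(\Gamma,k^Y)\rightrightarrows H^*(\Gamma,k^{Y\times Y})\big).$$
It is an $R$-submodule of $H^*(\Gamma,k^Y)=\bigoplus_iH^*(\Gamma_i)$. The dual of $\colim\HH_*\to H_*(\Gamma)$ is the restriction map
$$\eta:H^*(\Gamma)\longrightarrow\LL.$$

\begin{Lemma}\label{lemma_H1}
The map $\colim\HH_1\to H_1(\Gamma)$ is not injective.
\end{Lemma}
\begin{proof}
We show that $\eta$ is not onto in degree $1$. First note that the two maps $H^1(Q,k^Y)\rightrightarrows H^1(Q,k^{Y\times Y})$ coincide. Indeed, for $i\neq j$ the set $Q/Q_i\times Q/Q_j$ is free and contributes nothing to $H^1$. On an orbit in $Q/Q_i\times Q/Q_i$ the two projections differ by a translation of $Q/Q_i$, and translations act trivially on $H^1(Q,k^{Q/Q_i})=H^1(Q_i)$ because $Q$ is abelian.

Let $x\in H^1(\Gamma_0)$ be inflated from a nonzero homomorphism $Q_0\to k$. By the above, $(x,0,\dots,0)\in\LL$. A preimage under $\eta$ would be a nonzero homomorphism $\Gamma\to k$ vanishing on $\Gamma_1$ and $\Gamma_2$. But these two subgroups generate $\Gamma$.
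\end{proof}

\begin{Lemma}\label{lemma_support}
The $R$-modules $\Ker\eta$ and $\Coker\eta$ have dimension at most $s(\varphi)$.
\end{Lemma}
\begin{proof}
Consider the complex of $\Gamma$-modules
$$D^\bullet=\big(k\to k^Y\to k^{Y\times Y}\to k^{Y\times Y\times Y}\to\cdots\big),$$
whose differentials are the alternating sums of the pullbacks along the projections. Apply $H^*(\Gamma,-)$ to each term. The first two cohomology modules of the resulting complex are $\Ker\eta$ and $\Coker\eta$.

Substituting a $\Gamma_i$-fixed point of $Y$ for the first variable gives a $\Gamma_i$-equivariant contraction of $D^\bullet$. Hence the complex with terms $H^*(\Gamma_i,D^j)$ is exact. For $a\in H^*(\Gamma_i)$, the formula
$${\rm cor}(a)\cdot\xi={\rm cor}(a\cdot{\rm res}\,\xi)$$
shows that multiplication by ${\rm cor}(a)$ on the complex with terms $H^*(\Gamma,D^j)$ factors through this exact complex. So $\Ker\eta$ and $\Coker\eta$ are annihilated by the sum $J$ of the images of the corestrictions from $\Gamma_0,\dots,\Gamma_p$. These subgroups are normal, and Theorem \ref{th_benson} gives $\dim H^*(\Gamma)/J=s(\varphi)$.
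\end{proof}

\begin{Theorem}\label{th_criterion}
If $z(\Gamma_i)>s(\varphi)$ for all $i$, then
$$\depth(\Gamma)\leq s(\varphi)+1.$$
\end{Theorem}
\begin{proof}
Assume that $\depth(\Gamma)\geq s(\varphi)+2$. Lemma \ref{lemma_support} and Theorem \ref{th_ischebeck} give
$$\Hom_R(\Ker\eta,H^*(\Gamma))=0,\qquad \Ext^1_R(\Coker\eta,H^*(\Gamma))=0.$$
By the first equality $\eta$ is injective. By the second, $\LL\cong H^*(\Gamma)\oplus\Coker\eta$. Thus $\Coker\eta$ embeds into $\bigoplus_iH^*(\Gamma_i)$. The latter module has depth greater than $s(\varphi)$ by Theorem \ref{th_duflot}, so Theorem \ref{th_ischebeck} forces $\Coker\eta=0$. Therefore $\colim\HH_n\to H_n(\Gamma)$ is an isomorphism for all $n$. This contradicts Lemma \ref{lemma_H1}.
\end{proof}

\section{\bf Extensions by lattices}

In this section $P$ is a finite $p$-group. A \emph{$P$-lattice} is a $\ZZ[P]$-module which is free of finite rank over $\ZZ$. The sign $\simeq$ denotes an isomorphism in the derived category of $k[P]$-modules, and $\otimes$ between complexes is taken over $k$, with the diagonal action. We identify a simplicial module with its chain complex. By the Eilenberg--Zilber theorem this is compatible with tensor products. A complex is \emph{formal} if it is isomorphic in the derived category to a complex with zero differential.

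For an extension $1\to N\to E\to P\to 1$, consider the contractible simplicial set $E^{\bullet+1}$ with the diagonal left action of $E$, and put
$$T(E)=N\backslash E^{\bullet+1},\qquad \Ch(E)=k[T(E)].$$
The group $P$ acts freely on $T(E)$. For $K\leq P$ we denote by $E_K$ the preimage of $K$ in $E$. Then $K\backslash T(E)$ is a classifying space of $E_K$. Hence for every finite-dimensional $k[P]$-module $U$ there are isomorphisms
\begin{equation}\label{eq_ext}
H^*(E_K,U^*)\cong\Ext^*_{k[K]}(\Ch(E)\otimes U,k),
\end{equation}
which commute with restriction to subgroups of $K$.

For a $P$-lattice $L$ and $i\in\{1,2\}$, let $\KK_i(L)$ be the chain complex over $k$ of a space $K(L,i)$ on which $P$ acts, fixing the base point and inducing the given action on $\pi_i=L$. The Borel construction of such a space is a fibration over $BP$ with fibre $K(L,i)$ and with a section, so it is determined by the module $L$. Thus $\KK_i(L)$ is well defined up to $\simeq$. If $P$ acts by cellular maps, we may use cellular chains.

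\subsection{Quotients by deep sublattices}

For a lattice $L$, let $B(L)=L^{\bullet+1}/L$. This simplicial abelian group is the nerve of $L$, and it is free abelian in each degree.

\begin{Lemma}\label{lemma_truncation}
Let $L$ have rank $r$, let $B=B(L)$, and let $I$ be the degreewise augmentation ideal of $k[B]$. Then $k[B]\to k[B]/I^{r+1}$ is a quasi-isomorphism.
\end{Lemma}
\begin{proof}
Put $\bar L=L/pL$. The graded simplicial ring $\bigoplus_jI^j/I^{j+1}$ is the symmetric algebra $S(B/pB)$, which is the bar construction of the polynomial algebra $S(\bar L)$. Its homology algebra is ${\rm Tor}^{S(\bar L)}(k,k)=\Lambda(\bar L)$, generated in degree $1$ and weight $1$. So the homology of $I^j/I^{j+1}$ is $\Lambda^j(\bar L)$, concentrated in degree $j$.

It follows that the homology of $I^a/I^b$ lies in the degrees $a,\dots,b-1$. Therefore $k[B]/I^{r+1}$ has no homology above degree $r$, and for $j\leq r$ both maps
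$$H_j(k[B]/I^{r+1})\longleftarrow H_j(I^j/I^{r+1})\longrightarrow H_j(I^j/I^{j+1})=\Lambda^j(\bar L)$$
are isomorphisms. On the other hand, $H_*(k[B])$ is the Pontryagin algebra $\Lambda(\bar L)$ of a torus. The class $l_1\wedge\dots\wedge l_j$ is represented by the shuffle product of the $1$-cycles $[l_1]-[0],\dots,[l_j]-[0]$. This product lies in $I^j$, and its image in $H_j(I^j/I^{j+1})$ is $l_1\wedge\dots\wedge l_j$. So the map in question induces the identity of $\Lambda^j(\bar L)$.
\end{proof}

\begin{Proposition}\label{prop_splitting}
Let $1\to L\to E\to P\to1$ be an extension, where $L$ is a lattice of rank $r$. Let $q>r$ be a power of $p$, and let $L'\subseteq qL$ be a $P$-sublattice. Then
$$\Ch(E/L')\simeq\Ch(E)\otimes\KK_2(L').$$
\end{Proposition}
\begin{proof}
Put $T=T(E)$, $B=B(L)$ and $B'=B(L')\subseteq B$. The group $B$ acts freely on $T$ by
$$(l_0,\dots,l_m)\cdot(e_0,\dots,e_m)=(l_0e_0,\dots,l_me_m).$$
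This action is compatible with the actions of $P$ on $B$ and $T$, and $B'\backslash T=T(E/L')$.

A set-theoretic section $P\to E$ gives an isomorphism $T\cong B\times P^{\bullet+1}$ of simplicial $B$-sets. Hence, by Lemma \ref{lemma_truncation}, the $P$-equivariant map of $k[B]$-modules
$$k[T]\longrightarrow F:=k[T]/I^{r+1}k[T]$$
is a quasi-isomorphism. Every element of $B'$ has the form $qb$ with $b\in B$, and
$$[qb]-1=([b]-1)^q\in I^{r+1}.$$
So $B'$ acts trivially on $F$.

For a simplicial $k[B']$-module $X$, let $\beta(X)$ be the diagonal of the bisimplicial bar construction with terms $k[B'_m]^{\otimes t}\otimes X_m$. If $P$ acts compatibly on $X$, then it acts on $\beta(X)$. The functor $\beta$ preserves quasi-isomorphisms, since this holds for each fixed $t$. The module $k[T]$ is degreewise free over $k[B']$, so $\beta(k[T])\to k[B'\backslash T]$ is a quasi-isomorphism. The action on $F$ is trivial, so $\beta(F)=\beta(k)\otimes F$. Finally, $\beta(k)$ is the chain complex of the classifying space of $B'$, which is a $K(L',2)$ with a $P$-fixed base point. We obtain
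$$\Ch(E/L')\simeq\beta(k[T])\simeq\beta(F)\simeq \KK_2(L')\otimes\Ch(E).\qedhere$$
\end{proof}

\subsection{Monomial and cyclotomic lattices}

We call a $P$-lattice \emph{monomial} if it has a basis that $P$ permutes up to signs.

\begin{Lemma}\label{lemma_monomial}
If $L$ is monomial, then each of $\KK_1(L)$ and $\KK_2(L)$ is isomorphic in the derived category to a complex of finite-dimensional permutation modules with zero differential.
\end{Lemma}
\begin{proof}
Take for $K(L,i)$ a product of copies of $S^1$, respectively of $\mathbb{CP}^\infty$. The group $P$ permutes the factors, and a sign acts by complex conjugation. The standard product cell structure has zero differential, and $P$ permutes its cells. The stabilizer of a cell is a $p$-group, so it acts trivially on the line over $k$ spanned by that cell.
\end{proof}

\begin{Lemma}\label{lemma_formal}
Let $\zeta\neq1$ be a root of unity of $p$-power order, and let $C=\langle\zeta\rangle$. If $V$ is a finitely generated torsion-free $\ZZ[\zeta]$-module, then the complex of $k[C]$-modules $\KK_1(V)$ is formal.
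\end{Lemma}
\begin{proof}
First let $\zeta$ have order $p$ and let $V=\ZZ[\zeta]$, a lattice of rank $p-1$. The base point gives a splitting $k[B(V)]=k\oplus X$. Choose an integer $b$ that generates $k^\times$. Multiplication by $b$ on $V$ induces a $C$-equivariant endomorphism $f$ of $X$, which acts on $H_j(X)=\Lambda^j(V/pV)$ as $b^j$. For $1\leq j\leq p-1$ these scalars are distinct. View $X$ as a complex of modules over the polynomial ring $k[f]$. Then the localization map
$$X\longrightarrow\bigoplus_{j=1}^{p-1}X_{(f-b^j)}$$
is an equivariant quasi-isomorphism, and each summand has homology in a single degree. Hence $X$ is formal.

Next let $\zeta$ be arbitrary and let $C_p=\langle\zeta_p\rangle$ be the subgroup of order $p$ in $C$. Then $\ZZ[\zeta]=\Ind_{C_p}^C\ZZ[\zeta_p]$. So the torus of $\ZZ[\zeta]$ is the $C$-space ${\rm Map}_{C_p}(C,\mathbb T)$, where $\mathbb T$ is the torus of $\ZZ[\zeta_p]$. Give $\mathbb T$ an equivariant cell structure. The cellular complex of the product ${\rm Map}_{C_p}(C,\mathbb T)$ is the tensor induction of that of $\mathbb T$. Tensor induction over a field preserves quasi-isomorphisms and complexes with zero differential. Hence $\KK_1(\ZZ[\zeta])$ is formal, and so is $\KK_1(V)$ for every free $\ZZ[\zeta]$-module $V$.

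Finally, $\ZZ_{(p)}[\zeta]$ is a discrete valuation ring. So an arbitrary $V$ contains a free submodule $V_0$ of finite index prime to $p$, and $\KK_1(V_0)\to\KK_1(V)$ is a quasi-isomorphism.
\end{proof}

\begin{Proposition}\label{prop_cyclotomic}
Let $\zeta$ and $C$ be as in Lemma \ref{lemma_formal}, let $\OO=\ZZ[\zeta]$ and $G=\OO\rtimes C$. For every finite-dimensional permutation $k[G]$-module $U$, the cohomology $H^*(G,U)$ is detected by $\OO$ together with the finite subgroups of $G$.
\end{Proposition}
\begin{proof}
We may assume that $U=k[G/H]$ for a subgroup $H$ of finite index, so that $H^*(G,U)=H^*(H)$. For $D\leq G$, one of the components of the restriction to $H^*(D,U)$ is the restriction $H^*(H)\to H^*(D\cap H)$. It therefore suffices to prove that $H^*(H)$ is detected by $V=\OO\cap H$ and the finite subgroups of $H$.

This is trivial if $H=V$. Otherwise choose $h=(v,\zeta')\in H$ such that $\zeta'\neq1$ generates the image of $H$ in $C$. The sum of all elements of $\langle\zeta'\rangle$ is zero in $\OO$, so $h$ has the same order as $\zeta'$. Thus $H=V\rtimes C'$ with $C'=\langle h\rangle$, and $V$ is a finitely generated torsion-free $\ZZ[\zeta']$-module. By Lemma \ref{lemma_formal},
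$$H^*(H)\cong\Ext^*_{k[C']}(\KK_1(V),k)\cong\bigoplus_{i,j}H^i(C',H^j(V))$$
as $H^*(C')$-modules, and the kernel of the restriction to $V$ is the sum of the terms with $i\geq1$. The periodicity class $u\in H^2(C')$ acts injectively on this sum.

Suppose that a homogeneous class $\xi\neq0$ restricts to zero on $V$ and on all finite subgroups. Then all classes $u^t\xi$ are nonzero and restrict to zero on all finite subgroups. To see that this is impossible, consider the proper affine action of $H$ on $X=\OO\otimes_\ZZ\mathbb R$. If $\zeta^i\neq1$, then $1-\zeta^i$ divides $p$ in $\OO$. Hence the set $X_0$ of points with nontrivial stabilizer lies in $p^{-1}\OO$ and is discrete. The action on $X\setminus X_0$ is free, so
$$H^m_H(X,X_0)=H^m(X/H,X_0/H)=0\qquad\text{for } m>\dim X.$$
In these degrees $H^m(H)=H^m_H(X)$ embeds into $H^m_H(X_0)$, which is a product of cohomology groups of finite subgroups of $H$. For large $t$ this gives $u^t\xi=0$, a contradiction.
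\end{proof}

\section{\bf Groups of depth two and three}

\subsection{The construction}

Fix $n=p^a\geq3$ and a primitive $n$-th root of unity $\zeta$. Put
$$\OO=\ZZ[\zeta],\qquad C=\langle\zeta\rangle,\qquad G=\OO\rtimes C,\qquad \fa=p^2\OO,$$
$$P=G/\fa=(\OO/\fa)\rtimes C.$$
Then $P$ is a finite $p$-group and $\fa\cong\OO$ is a $P$-lattice. We record two properties of $P$. Since $\OO/(1-\zeta)=\ZZ/p$, its abelianization is $\ZZ/p\times C$, so its Frattini quotient is $Q=(\ZZ/p)^2$. Since $1-\zeta^i$ divides $p$ whenever $\zeta^i\neq1$, the group $C$ acts faithfully on $\OO/\fa$, so the centre of $P$ lies in $\OO/\fa$.

Define a permutation $P$-lattice $M$ with $c$ orbits on its basis by
$$M=\ZZ[P],\ \ c=1\quad\text{if } p=2;\qquad M=\ZZ[P]\oplus\ZZ[C],\ \ c=2\quad\text{if $p$ is odd}.$$

\begin{Lemma}\label{lemma_lattice}
There is a monomial $P$-lattice $L_1$ such that $M$ embeds into $L_1\oplus\fa$ as a $P$-sublattice of $p$-power index.
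\end{Lemma}
\begin{proof}
Let $p$ be odd and let $C_p\leq C$ have order $p$. The natural map $\ZZ[C]\to\ZZ[C/C_p]\oplus\OO$ becomes an isomorphism after inverting $p$. So we can take $L_1=\ZZ[P]\oplus\ZZ[C/C_p]$.

Let $p=2$. Choose a chain $P=P_0>P_1>\dots>P_t=1$ in which each term has index $2$ in the previous one and $P_a=\OO/\fa$. Let $\varepsilon_i$ be the $P_i$-lattice of rank one on which the nontrivial element of $P_i/P_{i+1}$ acts by $-1$. Inducing the embedding $\ZZ[P_i/P_{i+1}]\to\ZZ\oplus\varepsilon_i$ of index $2$, we get an embedding
$$\ZZ[P/P_{i+1}]\longrightarrow\ZZ[P/P_i]\oplus\Ind_{P_i}^P\varepsilon_i$$
of $2$-power index. Hence $\ZZ[P]$ embeds with $2$-power index into
$$\ZZ\oplus\bigoplus_{i=0}^{t-1}\Ind_{P_i}^P\varepsilon_i.$$
All summands are monomial. The summand with $i=a-1$ is $\ZZ[x]/(x^{n/2}+1)=\OO\cong\fa$, with $P$ acting through $C$. Let $L_1$ be the sum of the other summands.
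\end{proof}

Let $G$ act on $L_1$ through $P$, and put $E=L_1\rtimes G$ and $L=L_1\oplus\fa$. We get an extension $1\to L\to E\to P\to1$, and we regard $M$ as a sublattice of $L$. Choose a power $q$ of $p$ greater than the rank of $L$, and define
$$L'=qM,\qquad \Gamma=E/L'.$$
The group $\Gamma$ is an extension of $P$ by $L/L'$, so it is a finite $p$-group. As before, $\Gamma_K$ is the preimage of a subgroup $K\leq P$. We denote by $\varphi$ the composition $\Gamma\to P\to Q$.

Let $\Omega$ be the subgroup of $L/L'$ consisting of the elements annihilated by $p$. Since $L'\subseteq pL$, we have $\Omega=p^{-1}L'/L'\cong M/pM$ as $P$-modules. The subgroup $\Omega^K$ is central in $\Gamma_K$, and its rank is the number of $K$-orbits on the basis of $M$. Therefore
\begin{equation}\label{eq_centre}
z(\Gamma_K)\geq\dim_k\Omega^K\geq[P:K]+c-1,\qquad \dim_k\Omega^P=c.
\end{equation}

\subsection{Associated primes}

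\begin{Proposition}\label{prop_omega}
The ring $H^*(\Gamma)$ is detected by the subgroups $\Gamma_K$ with $[P:K]\geq n$. In particular, $\omega(\Gamma)\geq n$.
\end{Proposition}
\begin{proof}
The decomposition $E=L_1\rtimes G$ gives an isomorphism of simplicial $P$-sets $T(E)\cong B(L_1)\times T(G)$. Together with Proposition \ref{prop_splitting} this yields
$$\Ch(\Gamma)\simeq\Ch(G)\otimes\KK_1(L_1)\otimes\KK_2(L').$$
The lattices $L_1$ and $L'\cong M$ are monomial. By Lemma \ref{lemma_monomial}, the product of the last two factors is isomorphic to a complex of finite-dimensional permutation modules $U_j$, $j\geq0$, with zero differential. By \eqref{eq_ext} we obtain isomorphisms
$$H^m(\Gamma_K)\cong\bigoplus_{j=0}^mH^{m-j}(G_K,U_j^*)$$
for all $K\leq P$, and they commute with restrictions.

Each $U_j^*$ is a permutation module. By Proposition \ref{prop_cyclotomic}, $H^*(G,U_j^*)$ is detected by $\OO$ and the finite subgroups of $G$. It is then also detected by the larger subgroups $G_K$, where $K$ runs over the images of these subgroups in $P$. Hence $H^*(\Gamma)$ is detected by the corresponding $\Gamma_K$.

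The image of $\OO$ has index $n$ in $P$. A finite subgroup of $G$ embeds into $C$, so its image has index at least $|\OO/\fa|=p^{2n(p-1)/p}\geq n$. This proves the first assertion. The second follows from \eqref{eq_centre} and Lemma \ref{lemma_detection}.
\end{proof}

\subsection{Depth}

\begin{Lemma}\label{lemma_s}
$s(\varphi)=z(\Gamma)=c$.
\end{Lemma}
\begin{proof}
By \eqref{eq_centre}, $c\leq z(\Gamma)\leq s(\varphi)$. Let $A\leq\Gamma$ be an elementary abelian subgroup whose centralizer maps onto $Q$. Since $Q$ is the Frattini quotient of $P$, the centralizer maps onto $P$. So the image of $A$ in $P$ is central, and it lies in $\OO/\fa$.

As $L'\subseteq pL$, the projection $E\to G$ induces a homomorphism $\Gamma\to G/p\fa$. The image of $A$ under it lies in $\OO/p\fa$ and is annihilated by $p$. Hence it lies in $\fa/p\fa$, and the image of $A$ in $P$ is trivial. Thus $A\subseteq\Omega$. Using once more that the centralizer maps onto $P$, we get $A\subseteq\Omega^P$. So the rank of $A$ is at most $c$.
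\end{proof}

\begin{Theorem}\label{th_main}
For every prime $p$ and every integer $e$ there is a finite $p$-group $\Gamma$ such that
$$\omega(\Gamma)\geq e,\qquad \depth(\Gamma)=z(\Gamma)+1=\begin{cases}2,& p=2,\\ 3,& p \text{ odd}.\end{cases}$$
\end{Theorem}
\begin{proof}
Take the group constructed above, with $n\geq\max(e,3)$. Proposition \ref{prop_omega} gives $\omega(\Gamma)\geq n$. Each subgroup $\Gamma_i$ of Section 3 has the form $\Gamma_K$ with $[P:K]=p$. By \eqref{eq_centre} and Lemma \ref{lemma_s},
$$z(\Gamma_i)\geq p+c-1>c=s(\varphi).$$
So Theorem \ref{th_criterion} gives $\depth(\Gamma)\leq c+1$. On the other hand, $\omega(\Gamma)\geq3>c=z(\Gamma)$, so Theorems \ref{th_duflot} and \ref{th_green} give $\depth(\Gamma)>c$.
\end{proof}

\begin{Corollary}\label{cor_all}
Let $d\geq3$, or let $p=2$ and $d\geq2$. Then $\omega$ is unbounded on the finite $p$-groups of depth $d$. Every finite $p$-group of depth $1$ has $\omega=1$.
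\end{Corollary}
\begin{proof}
By the K\"unneth formula, $\Gamma\times(\ZZ/p)^t$ has depth $c+1+t$, and its cohomology is detected by the subgroups $\Gamma_K\times(\ZZ/p)^t$ with $[P:K]\geq n$. Now apply \eqref{eq_centre} and Lemma \ref{lemma_detection}. A $p$-group of depth $1$ has $z=1$ by Theorem \ref{th_duflot}, so the last assertion is a case of Theorem \ref{th_green}.
\end{proof}

\begin{Remark}
Carlson's conjecture is also stated in the following form: if $H^*(\Gamma)$ is detected by the centralizers of the elementary abelian subgroups of rank $n$, then $\depth(\Gamma)\geq n$. Each $\Gamma_K$ in Proposition \ref{prop_omega} lies in such a centralizer. So for every $n$ this detection property is compatible with depth $3$, and with depth $2$ when $p=2$.
\end{Remark}

\begin{Remark}
The primes are treated differently only in the choice of $M$ and in Lemma \ref{lemma_lattice}. For $p=2$ the lattice $\ZZ[\zeta_p]$ has rank one, which makes the complement to $\OO$ in the regular representation monomial. For odd $p$ we need a second orbit, and it raises the rank of the centre by one. We do not know whether $\omega$ is bounded on the $p$-groups of depth $2$ for odd $p$.
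\end{Remark}

\section{\bf Wreath products}

The groups of Section 5 are very large. To violate just the equality $\depth=\omega$, one can apply Theorem \ref{th_criterion} to much smaller groups. Let $W=\ZZ/p\wr\ZZ/p$. Its Frattini quotient is $Q=(\ZZ/p)^2$. Its centre has order $p$ and maps trivially to $Q$. We let $W$ act on $k[Q]$ through $Q$.

\begin{Proposition}\label{prop_small}
For $m\geq1$, the group $\Gamma=k[Q]^m\rtimes W$ of order $p^{mp^2+p+1}$ satisfies
$$\depth(\Gamma)=m+2,\qquad\omega(\Gamma)\geq pm+1.$$
Hence it is a counterexample to Carlson's conjecture whenever $(p-1)m\geq2$.
\end{Proposition}
\begin{proof}
Put $V=k[Q]^m$. Let $\varphi:\Gamma\to Q$ be the projection, and let $W_i\leq W$ and $\Gamma_i\leq\Gamma$ be the preimages of $Q_i$. The space $K(V,1)$ is a product of infinite lens spaces, which $W$ permutes through $Q$. Its standard cell structure has zero differential modulo $p$. As in Lemma \ref{lemma_monomial}, we obtain isomorphisms
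$$H^*(\Gamma)\cong H^*(W,H^*(V)),\qquad H^*(\Gamma_i)\cong H^*(W_i,H^*(V)),$$
which commute with restriction, and $H^*(V)$ is a sum of modules $k[Q/Q']$ with $Q'\leq Q$.

If $Q'\leq Q_i$, then $H^*(W,k[Q/Q'])$ is detected by $W_i$, by Shapiro's lemma. If $Q'=Q$, we use Quillen's lemma \cite[Proposition 3.1]{Quillen}: $H^*(W)$ is detected by the base subgroup $(\ZZ/p)^p$ and by the product of the centre with the top group. Each of these proper subgroups lies in some $W_i$. Hence $H^*(\Gamma)$ is detected by $\Gamma_0,\dots,\Gamma_p$. The centre of $\Gamma_i$ contains $V^{Q_i}\times Z(W)$, which has rank $pm+1$. By Lemma \ref{lemma_detection}, $\omega(\Gamma)\geq pm+1$.

If the centralizer of an elementary abelian subgroup $A$ maps onto $Q$, then it maps onto $W$. In that case the image of $A$ in $W$ is central and $A\cap V\subseteq V^Q$, so the rank of $A$ is at most $m+1$. Since $V^Q\times Z(W)$ is central, $s(\varphi)=z(\Gamma)=m+1<pm+1$. Theorem \ref{th_criterion} gives $\depth(\Gamma)\leq m+2$, and Theorems \ref{th_duflot} and \ref{th_green} give the opposite inequality.
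\end{proof}

\end{document}
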